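\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\C{{\bf C}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\Q{{\bf Q}}\def\F{{\bf F}}
\def\T{{\cal T}}\def\Sg{\Sigma}\def\hm{\hat\mu}
\def\hb{\hfill$\Box$\medskip}

\title{Three closed characteristics on real analytic symmetric star-shaped hypersurfaces in $\R^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it We prove that every real analytic, centrally symmetric, compact star-shaped hypersurface in $\R^6$ carries at least three prime closed characteristics. The bound is sharp. No convexity, pinching, non-degeneracy or index condition is assumed. For a $C^\infty$ hypersurface of this kind the same holds as soon as one closed characteristic is of finite type.}
\end{abstract}

\section{Introduction and main results}

Let $\Sg\subset\R^{2n}$ be a smooth compact hypersurface which is strictly star-shaped about the origin, and let $H$ be the positively homogeneous function of degree two with $H^{-1}(1)=\Sg$. A {\it closed characteristic} is a periodic solution on $\Sg$ of
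\begin{equation}\label{1.1}
\dot x=J\nabla H(x),
\end{equation}
where $J$ is multiplication by $i$ in $\C^n=\R^{2n}$. It is {\it prime} if it is taken with its minimal period. Let $\T(\Sg)$ be the set of geometrically distinct prime closed characteristics. We call $\Sg$ {\it symmetric} if $\Sg=-\Sg$, and we call a closed characteristic $x$ symmetric if $x(\R)=-x(\R)$. The multiplicity conjecture asserts that
\begin{equation}\label{1.2}
{}^\#\T(\Sg)\ge n .
\end{equation}

Rabinowitz \cite{Rab} found the first closed characteristic in 1978. For convex $\Sg$, Long and Zhu \cite{LZ} obtained $[n/2]+1$ of them in 2002, and Wang, Hu and Long \cite{WHL} proved (\ref{1.2}) for $n=3$ in 2007. In 2024, \c Cineli, Ginzburg and G\"urel \cite{CGG1} proved (\ref{1.2}) for all dynamically convex $\Sg$.

For general star-shaped $\Sg$ the conjecture is known when $n=2$ \cite{CGH,GHHM,LL2}. For $n\ge3$ it was proved under pinching conditions, in the symmetric case by Girardi \cite{Gir}. It was also proved for non-degenerate $\Sg$ under various index conditions \cite{GK,DLLW,FZ}. In particular, Duan, Liu, Long, Qi and Wang \cite{DLLQW} found three closed characteristics on a non-degenerate $\Sg\subset\R^6$ whose prime closed characteristics omit one of the Maslov-type indices $0$ and $-1$. As recalled in \cite{CGG2}, without extra conditions even a second closed characteristic is not known to exist.

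In this paper we treat symmetric hypersurfaces in $\R^6$, with arbitrary indices and with degenerate closed characteristics allowed.

\medskip
{\bf Theorem 1.1.} {\it Every real analytic symmetric compact star-shaped hypersurface in $\R^6$ carries at least three prime closed characteristics.}
\medskip

Irrational ellipsoids carry exactly three. Say that a closed characteristic is of {\it finite type} if every iterate $F$ of its Poincar\'e map satisfies $|F(v)-v|\ge c|v|^m$ near the fixed point $0$, for some $c,m>0$ depending on $F$. If $\Sg$ is analytic and $\T(\Sg)$ is finite, then all closed characteristics are of finite type by the \L ojasiewicz inequality. So Theorem 1.1 follows from the next result.

\medskip
{\bf Theorem 1.2.} {\it Let $\Sg\subset\R^6$ be a $C^\infty$ symmetric compact star-shaped hypersurface with $^\#\T(\Sg)<3$. Then it carries exactly two prime closed characteristics, the ratio of their periods is irrational, and neither of them is of finite type.}
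\medskip

These results fall short of the full conjecture. They need $n=3$ and the symmetry, and we have not excluded the infinitely degenerate configuration left in Theorem 1.2.

The proof has four steps. In Step A we show that the antiperiodic variational problem has no Morse cancellations on arbitrarily long intervals of periods. This gives a resonance identity without signs. In Step B we prove a Smith inequality with coefficients in $\Z_{(\ell)}$ which also controls the rank of the equivariant differential in each parity. It bounds the number of low-index critical points that can be uncancelled at the same time. Step C is a local theorem on periodic points near a partially degenerate extremum. Step D combines these with index iteration.

Several ideas come from earlier work. The dual functional is Viterbo's \cite{Vit}. Maximizing a bounded Betti number and spreading the maximum over long intervals by the Smith inequality is the method of \cite{CGG1}, which builds on \cite{She}. Lemmas 2.2 and 2.3 adapt arguments of Givental \cite{Giv} and Allais \cite{All} on projective spaces. Step C follows the method of Birkhoff and Lewis \cite{BL}.

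Throughout, $\{s\}$ is the fractional part of $s$, $\F_\ell$ is the field with $\ell$ elements, and $\Z_{(\ell)}$ is $\Z$ localized at the prime $\ell$. Inequalities between Laurent series in $q$ are meant coefficientwise.

\section{Critical point theory for closed characteristics on symmetric star-shaped hypersurfaces}

From now on $\Sg\subset\R^6$ is $C^\infty$ and symmetric. Put $h_0=\min_{|z|=1}H$ and $C_0=3\pi/h_0$. Choose $\kappa$ such that $\beta H+\frac K2|z|^2$ is uniformly convex whenever $K>\kappa|\beta|$. We call $(t,K)$ {\it admissible} if $t>0$, $K/\pi\notin\Q$ and $K>2\kappa(t+C_0+1)$. Integer multiples of admissible pairs are admissible.

Let $E^\pm$ be the space of $L^2_{loc}$ maps $u:\R\to\R^6$ with $u(s+1)=\pm u(s)$. Put $L=-J\frac d{ds}+K$. As in \cite{Vit,LLW,LL1}, define on $E^\pm$
$$\Psi^\pm_{t,K}(u)=\int_0^1\Big[\big(tH+\tfrac K2|\cdot|^2\big)^*(u)-\tfrac12L^{-1}u\cdot u\Big]ds,$$
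where $*$ is the Fenchel transform. This functional is even, homogeneous of degree two, invariant under time shifts and decreasing in $t$. Its non-zero critical points correspond to the non-zero solutions of (\ref{1.1}) with $x(t)=\pm x(0)$. If there is none, we call $t$ {\it regular} for that sign, and otherwise {\it singular}.

The functional is strictly convex along the Fourier modes of high frequency. Minimizing over these modes gives a homogeneous function on a finite-dimensional space. Let $B$ be the unit ball of that space, and let $Y^\pm_{t,K}\subset\partial B$ be the set where the function is negative. This set increases with $t$ and is equivariantly homotopy equivalent to $\{\Psi^\pm_{t,K}<0\}$. For regular $t$ it is the interior of a compact manifold with boundary. Its equivariant homotopy type does not change under deformations without non-zero critical points. The same applies to Hamiltonians that are piecewise constant in time, and to other time intervals.

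Let $d^\pm(K)$ be six times the number of $\omega\in(-K,0)$ with $e^{i\omega}=\pm1$. For small $t$, the sets $Y^+$ and $Y^-$ have the homotopy types of spheres of dimensions $d^+(K)+5$ and $d^-(K)-1$. We lower all degrees in the cohomology of $(B,Y^+_{t,K})$ by the odd number $d^+(K)+3$. For small $t$ this cohomology then lies in degree $3$.

We shall use two elementary properties. First, for $p\in\N$,
\begin{equation}\label{2.1}
\Psi^+_{pt,pK}\big(v(p\,\cdot)\big)=p^{-1}\Psi^\pm_{t,K}(v)
\end{equation}
whenever $v\in E^\pm$ and $v(p\,\cdot)\in E^+$. Second, let $u$ be supported in an interval $I$ and put $m_I(u)=\int_Ie^{KsJ}u(s)\,ds$. Solving $Lz=u$ by variation of constants shows:

\medskip\noindent
(S) {\it Outside $I$, the function $L^{-1}u$ depends only on $m_I(u)$. If $m_I(u)=0$, then $L^{-1}u$ is supported in $I$, and depends neither on the length of the time circle nor on the sign in the boundary condition.}

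\medskip
{\bf Lemma 2.1.} {\it Let $(t,K)$ be admissible and $t'\in[t+C_0,t+C_0+1]$, with $t$ and $t'$ regular. Then the inclusion $Y^+_{t,K}\subset Y^+_{t',K}$ is null-homotopic.}
\medskip

{\bf Proof.} Deform $tH$ and $t'H$ linearly to the Hamiltonians which both equal $2tH$ on $[0,\frac12]$, and which equal $0$ and $2(t'-t)H$ respectively on $[\frac12,1]$. This preserves their order and their time-one maps. Since $2(t'-t)H\ge6\pi|z|^2$, the inclusion factors through $\{\Psi_0<0\}\subset\{\Psi_{12\pi}<0\}$. Here $\Psi_c$ is the functional with Hamiltonian $\frac c2|z|^2$ on the second half.

Write $u=(u_1,u_2)$ according to the two halves, and $m=m_{[0,1/2]}(u_1)$. By (S),
$$\Psi_c(u)=\Phi(u_1)+Q_c(m,u_2)$$
with a quadratic form $Q_c$. The form $Q_c(0,\cdot)$ decreases in $c$. It is degenerate exactly when $c-K\in4\pi\Z$, and then its nullity is $6$. So $Q_0(0,\cdot)$ is non-degenerate, with a finite-dimensional negative space $V$, and $Q_{12\pi}(0,\cdot)$ has index at least $\dim V+12$.

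Completing the square, we retract $\{\Psi_0<0\}$ onto its subset where $(m,u_2)$ lies in a linear space $V'$ of dimension $6+\dim V$. There is a vector $(0,w)$ with $Q_{12\pi}(0,w)<0$ which is $Q_{12\pi}$-orthogonal to $V'$. The segments to $(0,w)$ contract that subset inside $\{\Psi_{12\pi}<0\}$. \hb

Let $\bar Y=Y/\{\pm1\}$, a subset of a real projective space ${\bf P}$, and let $\alpha$ generate $H^1({\bf P};\F_2)$. For regular $t$ put
$$T^\pm(t,K)={\rm coker}\big(\F_2[\alpha]\to H^*(\bar Y^\pm_{t,K};\F_2)\big),\qquad A^\pm(t,K)=\dim T^\pm(t,K).$$
Up to a shift, $T^\pm$ is the torsion submodule of $H^*_{\Z/2}(B,Y^\pm;\F_2)$, which is an $\F_2[\alpha]$-module of rank one.

\medskip
{\bf Lemma 2.2.} {\it We have $\alpha^{24}T^+(t,K)=0$. Hence
$$A^+(t,K)\le24\dim H^*(B,Y^+_{t,K};\F_2).$$}

{\bf Proof.} Define $T(U)$ in the same way for any open symmetric cone $U$. On $L^2([0,2],\R^6)$ consider two functionals. The first is $\Psi^+_{t,K}(u_1)+\Psi^+_{-t,K}(u_2)$, where $u_1,u_2$ are the restrictions to $[0,1]$ and $[1,2]$. The second is the antiperiodic dual functional of the Hamiltonian equal to $tH$ on $[0,1]$ and to $-tH$ on $[1,2]$. Let $U_1$ and $U_2$ be the cones where they are negative.

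The flow of the last Hamiltonian returns to the identity at time $2$, for every $t$. Deforming $t$ to $0$ shows that $U_2$ is equivariantly a linear sphere, so $T(U_2)=0$. By (S), the two functionals agree on the subspace $Z=\{m_{[0,1]}=m_{[1,2]}=0\}$ of codimension $12$.

After projectivizing, restriction from $U_i$ to $U_i\cap Z$ and the Gysin map compose to multiplication by $\alpha^{12}$, in either order. So the kernel and cokernel of restriction are killed by $\alpha^{12}$. Therefore $\alpha^{12}T(U_2\cap Z)=0$, and then $\alpha^{24}T(U_1)=0$.

By homogeneity, $U_1$ is equivariantly homotopy equivalent to the join of $Y^+_{t,K}$ and $Y^+_{-t,K}$. The equivariant cohomology of $(B,Y^+_{-t,K})$ has a free summand. By the K\"unneth formula over $\F_2[\alpha]$, a shifted copy of $T^+(t,K)$ embeds in $T(U_1)$. Finally, the Gysin sequence bounds the number of cyclic summands of $T^+$ by $\dim H^*(B,Y^+;\F_2)$. \hb

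{\bf Lemma 2.3.} {\it If $2t$ is regular for the sign $+$, then
$$A^+(2t,2K)\ge A^+(t,K)+A^-(t,K).$$}

{\bf Proof.} Let $b$ denote the total Betti number mod $2$, and let $\bar Y'$ be the complement of the closure of $\bar Y$ in ${\bf P}$. If $H^*({\bf P})\to H^*(\bar Y)$ has rank $i$, then $b(\bar Y)=i+A$. Lefschetz duality gives $b(\bar Y')=b({\bf P})-i+A$. Thus
$$2A=b(\bar Y)+b(\bar Y')-b({\bf P}).$$
The time shift by $\frac12$ is an involution of ${\bf P}$. Its fixed set consists of two projective spaces, whose total Betti numbers add up to $b({\bf P})$. By (\ref{2.1}), the fixed set in $\bar Y^+_{2t,2K}$ is $\bar Y^+_{t,K}\sqcup\bar Y^-_{t,K}$, and likewise for the complements. Apply the Smith inequality to $\bar Y$ and to $\bar Y'$, and add. \hb

\section{Index iteration theory and local invariants}

Suppose that $^\#\T(\Sg)\le2$. For large $t$ the set $Y^-_{t,K}$ contains the set defined by $h_0|z|^2$, a sphere whose dimension exceeds $d^-(K)$ by an arbitrarily large amount. So $H^*(\bar Y^-_{t,K};\F_2)$ changes with $t$, and a symmetric closed characteristic exists. The non-symmetric ones come in pairs. We may therefore assume:

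\medskip\noindent
(F) {\bf There are at most two prime closed characteristics, and all of them are symmetric.}
\medskip

Let $x$ be one of them, with minimal period $a_x$. Then $x(s+a_x/2)=-x(s)$. Following the flow for half a period and multiplying by $-1$ gives a symplectic germ $\psi$ of $(\R^4,0)$ whose square is the Poincar\'e map. Let $\mu(x^j)$ be the lower Conley--Zehnder index of the $j$-th iterate, which is the Maslov-type index plus one. Let $\hm(x)$ be the mean index, and put $\rho_x=\hm(x)/a_x$.

For each $k\in\N$, the orbit $x$ gives a critical circle at $t=ka_x/2$ for the sign $(-1)^k$. The Gromoll--Meyer splitting produces a $d\psi$-invariant germ $g_k$ on $V_k=\ker(d\psi^k-I)$ with an isolated critical point. Let $C_*(k;\F)$ be its critical groups. We use the following standard facts. For (a) and (b) see \cite{GM,Vit,LLW,LL1}. For (c), both sides are computed by a generating function of $\psi^{2j}$; cf. \cite{GG1,GHHM,LL2}.

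\medskip
{\bf Proposition 3.1.} {\it (a) If $k'|k$, then $g_{k'}$ is equivalent to the restriction of $g_k$ to $V_{k'}$. In particular $C_*(k;\F)$, with the action of $d\psi$, depends only on $V_k$.

(b) Across one singular value $t$, the relative homology of the sets $Y^\pm$, and its equivariant versions, are direct sums over the critical circles. A circle contributes the homology of a bundle over it whose fibre has homology $C_*(k;\F)$, shifted by the Morse index. This index is $d^\pm(K)+\rho_xt+O(1)$. For $k=2j$ it equals $d^+(K)+2+\mu(x^j)$.

(c) Shifted by $\mu(x^j)$, the group $C_*(2j;\F)$ is the local Floer homology of $\psi^{2j}$. Its Euler characteristic is the fixed point index of $\psi^{2j}$.}
\medskip

The map $u\mapsto-u(\cdot+1/k)$ fixes the critical point and acts on the negative space of the Hessian. Its non-real eigenvalues come in pairs, and its $\pm1$-eigenspaces belong to the problems with $k=1$ or $2$. So the parity of the Morse index depends only on the parity of $k$. Moreover, its square preserves orientation. Hence the rational $S^1$-equivariant local homology of $x^j$ is
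$$W(x^j)=C_{*-\mu(x^j)}(2j;\Q)^{d\psi^2}.$$
We call $x^j$ {\it visible} if $W(x^j)\ne0$, and we say that $x^j$ {\it has degree} $p$ if $W_p(x^j)\ne0$. The orbit $x$ is visible if some iterate is. Let $w_t(q)$ be the sum of the Poincar\'e polynomials of the $W(x^j)$ with $ja_x=t$. In our grading, the relative equivariant cohomology across $t$ has series $q^{-1}w_t$.

Let $e^{2\pi i\theta_l}$ be the eigenvalues of the first kind of $d\psi^2$ on the unit circle, with $\pm1$ counted with half their multiplicity. There are at most two, and we call the $\theta_l$ the {\it angles} of $x$. Since $d\psi^2$ is a square, it has an even number of eigenvalues in $(-1,0)$. So $\hm(x)\equiv2\sum\theta_l\pmod2$.

Put $\sigma(s)=1-2\{s\}$ for $s\notin\Z$ and $\sigma(s)=0$ for $s\in\Z$. Let $\nu_j$ be the number of $l$ with $j\theta_l\in\Z$. By the iteration formula \cite[Chapter 8]{Lon} and Proposition 3.1(a), the degrees of $x^j$ are
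\begin{equation}\label{3.1}
j\hm(x)+\sum_l\sigma(j\theta_l)+h,\qquad |h|\le\nu_j .
\end{equation}
The values $h$ and their multiplicities depend only on the set $\{l:j\theta_l\in\Z\}$. The degree (\ref{3.1}) has the parity of $h+{}^\#\{l:j\theta_l\notin\Z\}$.

If $|h|=\nu_j>0$ occurs, then $g_{2j}$ has a strict extremum. By Proposition 3.1(a):

\medskip\noindent
(E) {\it In this case $C_*(k;\F)$ is one-dimensional whenever $V_k\subset V_{2j}$, and $d\psi^2$ acts trivially on it.}
\medskip

Call $x^j$ {\it resonant} if $j\theta_l\in\Z$ for all $l$. If resonant iterates exist, they are those with $N_x|j$ for some $N_x$, and $e_x=N_x\hm(x)/2$ is an integer. A non-resonant iterate is either non-degenerate, or has $\nu_j=1$ and one angle with $j\theta_l\notin\Z$. Consequently:

\medskip\noindent
(N) {\it A visible non-resonant iterate has only one degree. If that degree is even, then $\dim W(x^j)=1$.}

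\medskip
{\bf Lemma 3.2.} {\it The dimension of $H^*(B,Y^+_{t,K};\F)$ is bounded, uniformly in the field and in the regular admissible pair $(t,K)$. If the characteristic of $\F$ is zero or large, this cohomology lies in degrees $\rho_xt+O(1)$ with $x$ visible. The function $A^+$ is bounded.}
\medskip

{\bf Proof.} By Lemma 2.1 this cohomology injects into $H^*(Y^+_{t',K},Y^+_{t,K})$. Boundedly many critical circles lie in $[t,t']$, and only finitely many groups $C_*(k)$ occur. Apply Proposition 3.1(b) and Lemma 2.2. \hb

Fix $\rho>0$ and consider the orbits with $\rho_x=\rho$. Given $L_0$ and $\epsilon>0$, a {\it recurrence event} consists of an even integer $d$ and integers $k_x$ such that
$$|k_x\hm(x)-d|<\epsilon,\qquad {\rm dist}(k_x\theta_l,\Z)<\epsilon$$
for all these orbits and all their angles; cf. \cite{LZ,GG2}. Translations of a compact group are minimal on each orbit closure, so such $d$ occur with bounded gaps. This remains true if we require $k_x\theta_l$ to lie just below an integer, for one given irrational angle.

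We always take $L_0$ large and then $\epsilon$ small. By (\ref{3.1}), if $1\le j\le L_0$ and $x^j$ has degree $p$ with parameter $h$, then the corresponding degrees of $x^{k_x+j}$ and $x^{k_x-j}$ are
\begin{equation}\label{3.2}
d+p\qquad\mbox{and}\qquad d-p+2h<d+2 .
\end{equation}
The {\it central} iterates $x^{k_x}$ have degrees in $[d-2,d+2]$.

Finally, we need the theorem on symplectically degenerate maxima.

\medskip
{\bf Theorem 3.3.} (\cite{GHHM}; see also \cite{GG2,FP}) {\it Suppose that an isolated prime closed characteristic $x$ on a star-shaped hypersurface in $\R^{2n}$ has even mean index, and that the local Floer homology of its Poincar\'e map is non-zero in degree $\hm(x)+n-1$. Then there are infinitely many prime closed characteristics.}
\medskip

Under (F), therefore, no prime closed characteristic has both mean index $2$ and degree $4$.

\section{Proof of the main theorem}

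We assume (F) throughout.

\medskip
{\bf Step A:} {\it A resonance identity for the antiperiodic problem.}
\medskip

Let $j'$ be the odd part of $j$. Call $j$ {\it marked} for $x$ if $C_*(j';\F_2)^{d\psi}\neq0$. This depends only on the greatest common divisor of $j$ with a fixed odd number. Let $\delta'_x$ be the density of the marked integers; it is the same among the odd integers. Put $\delta_x=2\delta_x'/\hm(x)$ if $\delta'_x>0$, and $\delta_x=0$ otherwise.

\medskip
{\bf Theorem 4.1.} {\it (i) The orbits with $\delta'_x>0$ have a common ratio $\rho_x=\rho_0>0$, and $\sum_x\delta_x=1$.

(ii) For each $x$, the groups $C_*(k;\F_2)^{d\psi}$ with $k$ odd all lie in degrees of one parity.}
\medskip

{\bf Proof.} By Lemma 3.2, $A^+$ attains its maximum at some $(t_0,K_0)$, and hence for all $t$ in an interval $I$ around $t_0$. Lemma 2.3 then gives $A^-(t,2^pK_0)=0$ for all $p\ge0$ and all regular $t\in2^pI$. For these $t$,
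$$H^*(\bar Y^-_t;\F_2)=\F_2[\alpha]/\alpha^{i(t)}.$$
So the relative cohomology across a singular value is spanned by consecutive powers of $\alpha$. It is a module over the cohomology of the critical circles, so $\alpha^2$ kills it, and its dimension is at most $2$.

By the Wang sequence, the circle belonging to $(x,k)$ contributes $2\dim C_*(k;\F_2)^{d\psi}$ to that dimension. Hence each marked odd $k$ with $ka_x/2\in2^pI$ raises $i(t)$ by exactly $2$, and nothing else changes $i(t)$. Its local homology lies in the degrees $i(t)$ and $i(t)+1$, where $i(t)$ is the value just before the jump. This proves (ii).

It also gives $i(t)=d^-(2^pK_0)+\rho_xt+O(1)$ on $2^pI$ whenever $\delta'_x>0$. Such an $x$ exists by the first paragraph of Section 3. Letting $p\to\infty$, we see that these ratios agree. Counting the jumps of $i(t)$ gives $\rho_0=2\sum_x\delta'_x/a_x$, which is (i). \hb

{\bf Lemma 4.2.} {\it (i) If $x^j$ is visible and non-resonant, then $j$ is marked.

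(ii) If $x$ has resonant iterates, then the marked integers form $e_x\delta_x$ residue classes mod $N_x$. This set of classes is invariant under $j\mapsto-j$. If $N_x$ is even, the classes $0$ and $N_x/2$ are both marked or both unmarked.}
\medskip

{\bf Proof.} If $V_{j'}=0$, then (i) is clear. Otherwise $\nu_j=1$ and $V_{2j}=V_{j'}$. On this space $d\psi$ has odd order. So $d\psi$ and $d\psi^2$ have the same invariants, and non-zero invariants over $\Q$ give non-zero invariants over $\F_2$. Part (ii) holds because being marked depends only on the greatest common divisor of $j$ with the odd part of $N_x$. \hb

{\bf Step B:} {\it An integral Smith inequality and its consequences.}
\medskip

In this step $Y=Y^+$. Fix a prime $\ell$ and a regular admissible $(t,K)$. The $S^1$-equivariant cochains of $(B,Y_{t,K})$ over $\Z_{(\ell)}$ are equivalent to a minimal model $(\Lambda,D)$; cf. \cite{AP}. Here $\Lambda$ is a finitely generated free graded $\Z_{(\ell)}[u]$-module, $\deg u=2$, and $D\equiv0$ mod $(\ell,u)$.

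The generators of $\Lambda$ are counted by the Poincar\'e polynomial $P_t(q)$ of $H^*(B,Y_{t,K};\F_\ell)$. Put $f(t,K)=P_t(1)$. Let $r(t,K)$ be the rank over $\Q(u)$ of the part of $D$ going from even to odd degrees.

\medskip
{\bf Lemma 4.3.} {\it If $\ell t$ is regular, then
$$f(\ell t,\ell K)\ge f(t,K),\qquad r(\ell t,\ell K)\ge r(t,K).$$
If equality holds for $f$, then $H^*_{S^1}(B,Y_{\ell t,\ell K};\F_\ell)$ is free over $\F_\ell[u]$.}
\medskip

{\bf Proof.} By (\ref{2.1}), the $\Z/\ell$-fixed part of $(B,Y_{\ell t,\ell K})$ is $(B,Y_{t,K})$, with $S^1$ acting through its $\ell$-th power. A model for this action is $(\Lambda,D)$ with $u$ replaced by $\ell u$. Outside the fixed part, all stabilizers are finite of order prime to $\ell$. So restriction to the fixed part is an isomorphism on equivariant cohomology over $\Z_{(\ell)}$ after inverting $u$.

Now set $u=1$ in both models. We get two $\Z/2$-graded finite free complexes over the discrete valuation ring $\Z_{(\ell)}$ with isomorphic cohomology. The differential of the one belonging to the fixed part is $D|_{u=\ell}$, which vanishes mod $\ell$. That complex is therefore isomorphic to a direct summand of the other. This gives both inequalities.

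If the two ranks are equal, then the differential for $(\ell t,\ell K)$ vanishes mod $\ell$ at $u=1$. By homogeneity it vanishes mod $\ell$ identically. \hb

For $\rho\ne0$, let $M^\rho_+$ be the sum, over the orbits with $\rho_x=\rho$, of $2/\hm(x)$ times the mean over $j$ of $\dim W_{\rm even}(x^j)$. Define $M^\rho_-$ in the same way with $W_{\rm odd}$, and put $M_\pm=\sum_\rho M^\rho_\pm$. Let $w^\rho_t$ be the part of $w_t$ coming from these orbits.

\medskip
{\bf Lemma 4.4.} {\it Every visible orbit has positive mean index. The numbers $M^\rho_\pm$ are integers, and $M_+-M_-=1$.

Let a regular admissible $(t_1,K_1)$ and a length be given. For every large prime $\ell$ there are $K$ and an interval $S$ of that length, as far out as we wish, with the following properties. For regular $t\in S$ we have $r(t,K)\ge r(t_1,K_1)$ and $P_t=\sum_\rho P^\rho_t$. Here $P_t^\rho$ counts $M^\rho_+$ generators of odd degree and $M^\rho_-$ of even degree, all in degrees $\rho t+O(1)$. Across a singular value $t\in S$,
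\begin{equation}\label{4.1}
q^{-1}w^\rho_t\le P^\rho_{t-},\qquad P^\rho_{t+}-P^\rho_{t-}=(q-q^{-1})w^\rho_t .
\end{equation}}

{\bf Proof.} Let $I_1\ni t_1$ be a short interval of regular values. By Lemma 3.2, $f$ attains a maximum on the regular pairs $(\ell^pt,\ell^pK_1)$ with $t\in I_1$ and $p\ge0$. It does so on some interval $I$. By Lemma 4.3, at the regular points of $\ell^pI$, $p\ge1$, the equivariant cohomology over $\F_\ell$ is free and $r\ge r(t_1,K_1)$.

For large $p$, choose $S\subset\ell^pI$ containing no period $ja_x$ with $\ell|j$. Such an $S$ can have length $\ell\min a_x/3$. For large $\ell$, the relative equivariant cohomology over $\F_\ell$ across $t\in S$ has series $q^{-1}w_t$ and is killed by $u$. It therefore maps to zero in a free module. So the long exact sequence shows that it is the quotient of the free module at $t-$ by the free module at $t+$. This gives (\ref{4.1}) for $P_t$ and $w_t$. By Lemma 3.2, different ratios occupy disjoint ranges of degrees when $S$ is far out. Hence (\ref{4.1}) holds for each $\rho$.

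By (\ref{4.1}), the number $M$ of odd generators in $P^\rho_t$ is constant on $S$. The sum of their degrees is $M\rho t+O(1)$, and at each singular value it increases by twice the dimension of the even part of $w^\rho_t$. The same holds with the parities exchanged. The errors do not depend on $\ell$. Taking $S$ long shows that $\rho>0$ for visible orbits, and that the numbers of generators are $M^\rho_\pm$.

Finally, the Euler characteristic of $(B,Y)$ is that of its $S^1$-fixed part, a six-dimensional ball relative to its boundary. In our grading this gives $M_+-M_-=1$. \hb

Let $m_p$ be the total dimension of all the groups $W_p(x^j)$. It is finite, and it vanishes for $p$ sufficiently negative. Let $\Pi_t$ be the Poincar\'e series of $H^*_{S^1}(B,Y_{t,K};\Q)$. The long exact sequences give the Morse identity
\begin{equation}\label{4.2}
\frac{q^3}{1-q^2}+\sum_{s<t}w_s=\Pi_t+(1+q)U_t .
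\end{equation}
Here $U_t$ is a Laurent polynomial. At a singular value $t$ it increases by a non-negative polynomial which is at most $q^{-1}w_t$ and at most $\Pi_{t-}$. By Lemmas 3.2 and 4.4, any given coefficient of $\Pi_t$ vanishes for large $t$.

\medskip
{\bf Theorem 4.5.} {\it (i) For $p\ge3$, the number $m_p$ equals $M_+$ if $p$ is even and $M_-$ if $p$ is odd. The number $c=M_+-m_2$ is non-negative. If $c>0$, there is a ratio $\rho$ such that at each recurrence event for $\rho$ well inside $S$, some central iterate has degree $d+2$.

(ii) If $c=0$, there are periods
\begin{equation}\label{4.3}
s_1<s_2\le s_3<s_4
\end{equation}
such that $s_1,s_3$ carry iterates of degree $1$, and $s_2,s_4$ carry iterates of degree $2$.}
\medskip

{\bf Proof.} Summing (\ref{4.1}) gives, for regular $t<t'$ in $S$,
\begin{equation}\label{4.4}
\frac{P^\rho_t-P^\rho_{t'}}{1-q^2}=q^{-1}\sum_{t<s<t'}w_s^\rho .
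\end{equation}
So the contribution $m^\rho_p$ of the ratio $\rho$ to $m_p$ equals $M^\rho_\pm$ for all $p$ well inside $\rho S$. Choose a recurrence event there. By (\ref{3.2}), $m^\rho_{d+p}=m^\rho_p$ for any fixed $p\ge3$. Also $m^\rho_{d+2}-m^\rho_2$ is the contribution of the central iterates to degree $d+2$. This proves (i).

Define integers $u_p$ by
$$\sum_sw_s-\frac{q^4}{1-q^2}=(1+q)\sum_pu_pq^p .$$
By (i), $u_p+u_{p-1}=M_-$ for $p\ge3$. Hence for odd $p\ge3$,
\begin{equation}\label{4.5}
u_p=u_3=m_3-m_2+u_1=u_1+c-1 .
\end{equation}

We claim that $r(t,K)=u_3$ for $t$ in the middle of $S$. By (\ref{4.4}) and the constancy of the $m_p^\rho$,
$$\frac{P_t}{1-q^2}=q^{-1}\sum_{s>t}w_s .$$
On the other hand $P_t/(1-q^2)=\Pi_t+(1+q)\sum_pb_pq^p$, where $b_p$ is the rational rank of $D$ on $\Lambda^p$. Eliminating $\Pi_t$ by (\ref{4.2}), we find that $\sum_p(b_p-u_{p+1})q^p$ is a Laurent polynomial. Since $b_p=r(t,K)$ for large even $p$, the claim follows.

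Now take any regular admissible $(t_1,K_1)$. Restriction to small $t$ is an isomorphism on rational equivariant cohomology after inverting $u$, and for small $t$ there is nothing below degree $3$. So all classes in $H^1_{S^1}(B,Y_{t_1,K_1};\Q)$ are torsion. The number of cyclic torsion summands of odd degree is at most $r(t_1,K_1)$. By Lemma 4.4, the claim and (\ref{4.5}),
\begin{equation}\label{4.6}
\dim H^1_{S^1}(B,Y_{t_1,K_1};\Q)\le u_1+c-1 .
\end{equation}

Fix a large $K_1$ and let $t_1$ increase. By (\ref{4.2}), classes of degree $1$ are born only at periods carrying degree $1$. They die only at strictly later periods carrying degree $2$. In total $u_1$ classes are born, and all of them die. If $c=0$, then (\ref{4.6}) says that $u_1\ge1$ and that they are never all present together. So the first death $s_2$ is no later than the last birth $s_3$. There is a birth $s_1<s_2$ and a death $s_4>s_3$, which proves (ii). \hb

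{\bf Step C:} {\it Periodic points near a partially degenerate extremum.}

\medskip
{\bf Lemma 4.6.} {\it Let $F$ be a $C^\infty$ symplectic germ of $(\R^4,0)$ with eigenvalues $1,1,e^{\pm2\pi i\theta}$, where $\theta\notin\Q$. Suppose that $|F(v)-v|\ge c|v|^m$ near $0$ for some $c,m>0$, and that the fixed point index of $0$ is $1$. Then other periodic orbits of $F$ accumulate at $0$.}
\medskip

{\bf Proof.} Fix $N>m$, to be chosen large. Constants below may depend on $N$, but the exponents $A$ and $A_1$ depend only on $m$. By the normal form theorem \cite{Tak}, in suitable symplectic coordinates $(z,w)\in\R^2\times\C$,
$$F=F_0+O(|v|^N),\qquad F_0=R\circ\exp X_G,\qquad R(z,w)=(z,e^{2\pi i\theta}w).$$
Here $G$ is a polynomial in $z$ and $\iota=\pi|w|^2$. Its quadratic part depends only on $z$ and has a nilpotent Hamiltonian vector field. Put $g(z)=G(z,0)$. Then $|\nabla g|\ge c'|z|^m$, and $\exp X_g$ has index $1$ at $0$.

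Since $dX_g(0)$ is nilpotent, it has arbitrarily small norm in a suitable basis. By Yorke's bound \cite{Yor}, the periods of the non-constant closed orbits of $X_g$ tend to infinity as these orbits shrink to $0$. So the vector field $X_g$ also has index $1$, and the planar function $g$ has a strict extremum. Replacing $F$ by $F^{-1}$ if necessary, we assume that it is a minimum. Then $c'|z|^{m+1}\le g\le C|z|^2$, after decreasing $c'$.

For small $E>0$ let $\gamma_E$ be the closed level curve $g=E$ near $0$. Let $T(E)$ be its period, and let $\Theta(E)$ be the time integral of $\partial_\iota G(z,0)$ along it. Then
$$T\to\infty,\qquad T=O(E^{-m/2}),\qquad\Theta=o(T)\qquad\mbox{as }E\to0 .$$
Both $T$ and $\Theta$ are derivatives of integrals of polynomials over a semi-algebraic family of sets. They are therefore definable in the o-minimal structure $\R_{\rm an,exp}$ \cite{CLR}. So $T'$ and $\Theta'/T'$ have limits as $E\to0$. These limits must be $-\infty$ and, by l'H\^opital's rule, $0$.

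For large $k\in\N$ define $E_k$ by $T(E_k)=k$, and put $\lambda_k=k\theta+\Theta(E_k)$. Then $\lambda_{k+1}-\lambda_k\to\theta$. Hence there are infinitely many $k$ for which $\lambda_k$ stays a fixed distance away from $\Z$. Take such a $k$, and write $E=E_k$.

Let $(\xi,\varphi)$, with $\varphi\in\R/\Z$, be action-angle variables of $g$ on $\{E/2<g<2E\}$, with $\xi=0$ on $\gamma_E$. They are given by quadratures whose denominators are powers of $|\nabla g|$ and of $T$. So the first two derivatives of this chart and of its inverse are $O(E^{-A})$. The same bound holds for $k$, and for $dF_0^j$ along $\gamma_E$ when $j\le k$. To first order along $\gamma_E$, the map $F_0^k$ is
\begin{equation}\label{4.7}
(\xi,\varphi,w)\mapsto(\xi,\ \varphi+\tau\xi,\ e^{2\pi i\lambda_k}w),\qquad|\tau|=|T'|/T^2\ge c''E^m .
\end{equation}

Choose $A_2$ large in terms of $m$, and then $N$ large in terms of $A_2$. Compare each $F$-orbit starting in the tube $|\xi|+|w|\le E^{A_2}$ with an $F_0$-orbit on $\gamma_E$, using variation of constants and the bound on $dF^j_0$. This shows that $F^k$ differs from (\ref{4.7}) by a map whose $C^1$-norm on the tube is $O(E^{A_2-A_1})$, and whose size on $\gamma_E$ is $O(E^{N/(m+1)-A_1})$.

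By the contraction principle there is a closed $C^1$ curve $(\xi(\varphi),\varphi,w(\varphi))$ in the tube on which $F^k$ preserves $\varphi$ and $w$. Let $\xi'(\varphi)$ be the $\xi$-coordinate of the image. Since $F$ is exact near $0$, we have $\oint(\xi'-\xi)\,d\varphi=0$. So $F^k$ has a fixed point on this curve. The resulting periodic orbits differ from $0$ and shrink to $0$ as $k\to\infty$. \hb

{\bf Step D:} {\it Proof of Theorem 1.2.}
\medskip

For a ratio $\rho>0$, measure the period $t$ by the variable $\rho t/2$. The resonant iterates of $x$ then occur at the integers in $e_x\Z$. By Lemma 4.2(i), its visible non-resonant iterates occur with frequency at most $\delta_x$. We distinguish two cases.

\medskip
{\bf Case 1.} {\it Some orbit $y$ has visible resonant iterates, and $e_y=1$.}
\medskip

Let $x$ be the other orbit, if there is one. By Lemma 4.2(ii) and Theorem 4.1, the number of marked classes of $y$ is $\delta_y\le1$, and only the class $0$ can be marked. So all visible iterates of $y$ are resonant, and $\delta_x,\delta_y\in\{0,1\}$.

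\medskip
{\bf Claim 1.} {\it There are no periods as in (\ref{4.3}).}
\medskip

Consider first an orbit all of whose visible iterates are resonant. Its degrees are $2ek+h$ with $e,k\ge1$ and $|h|\le2$. The values of $h$ do not depend on $k$, and if $h=-2$ occurs it is the only value. So at most one iterate has degree $1$, at most one has degree $2$, and if both exist they coincide. If both orbits are of this kind, then (\ref{4.3}) would give $\{s_1,s_3\}=\{s_2,s_4\}$, which is absurd.

Suppose now that $x$ has a visible non-resonant iterate. Then $\delta_x=1$, so $\delta'_x=\hm(x)/2$. It is enough to show that the degrees $1$ and $2$ do not both occur among the iterates of $x$. Indeed, the missing degree then occurs at no more than one period.

Assume first that no eigenvalue of $d\psi$ is a root of unity of even order. Then $V_{2j}=V_{j'}$ for all $j$. By Theorem 4.1(ii) and the constant parity of $\mu(x^j)$, all degrees of the iterates of $x$ have one parity.

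Assume next that $d\psi$ has such an eigenvalue, and that $x^j$ has degree $1$. If $x^j$ were resonant, we would have $e_x=1$, and the argument given for $y$ would exclude visible non-resonant iterates. So $x^j$ is non-resonant. By parity it has exactly one angle with $j\theta_l\notin\Z$, and $h=0$. Then (\ref{3.1}) gives $j\hm(x)<2$.

Thus $0<\delta'_x<1$. Hence the remaining pair of eigenvalues of $d\psi$ has odd order $o\ge3$, and the marked integers are exactly those not divisible by $o$. Therefore $\hm(x)=2(o-1)/o\ge4/3$. It follows that $j=1$ and that the other angle is an integer.

All iterates of order not divisible by $o$ now have the same kernel as $x$, and so have odd degree. The other iterates are resonant, with mean index at least $4$. One of them could have degree $2$ only with $h=-2$. But then $o$ would be marked by (E). This proves Claim 1.

\medskip
By Theorem 4.5 we conclude that $c>0$. Only $x$ can have an irrational angle $\theta_l$. If it does, choose the recurrence event with $k_x\theta_l$ just below an integer, so that $x^{k_x}$ has degree at most $d$. In any case, some orbit $z\in\{x,y\}$ has two rational angles and a resonant iterate with $h=2$.

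By (E), every iterate of $z$ is visible and every integer is marked. So $\delta_z=1$ and $\hm(z)=2$. We show that $N_z=1$. This is clear if $z=y$, since all visible iterates of $y$ are resonant.

If $z=x$, then $\theta_1+\theta_2\in\Z$. So $x^j$ has degree $2j+2$ when $N_x|j$, and degree $2j$ otherwise. For $p\ge3$, the contribution of $y$ to $m_p$ depends only on the parity of $p$. If $N_x\ge2$, then $m_{2N_x+2}=m_{2N_x}+2$, contrary to Theorem 4.5(i).

So $z$ itself has mean index $2$ and degree $4$, which contradicts Theorem 3.3. Case 1 does not occur.

\medskip
{\bf Case 2.} {\it Every orbit $x$ with visible resonant iterates has $e_x\ge2$.}

\medskip
{\bf Claim 2.} {\it $M_+=1$ and $M_-=0$.}
\medskip

Fix $\rho$. Let $\vartheta$ be the density of the integers at which visible resonant iterates of ratio $\rho$ occur. They form at most two progressions $e\Z$ with $e\ge2$. So $\vartheta\le2/3$, with equality only if $\{e_x,e_y\}=\{2,3\}$.

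Let $D_+$ and $D_-$ be the frequencies of the visible non-resonant iterates of ratio $\rho$ with even and odd degree. By (\ref{4.1}), each period in $S$ carries dimension at most $M^\rho_\pm$ in the corresponding parity. Averaging over long intervals $S$ and using (N), we get
\begin{equation}\label{4.8}
M^\rho_+(1-\vartheta)\le D_+,\qquad M_-^\rho(1-\vartheta)\le M^\rho_-D_-,\qquad D_++D_-\le\sum_{\rho_x=\rho}\delta_x .
\end{equation}
By Theorem 4.1, $M^\rho_\pm=0$ for $\rho\ne\rho_0$.

Suppose that $M_-\ge1$, so that $M_+\ge2$. Then (\ref{4.8}) gives $3(1-\vartheta)\le D_++D_-\le1$. Hence $\{e_x,e_y\}=\{2,3\}$, say $e_x=2$, and $D_+=2/3$, $D_-=1/3$. Moreover, no resonant class is marked.

By Lemma 4.2(ii), the integers $2\delta_x$ and $3\delta_y$ are then even. Since $\delta_x+\delta_y=1$, this forces $\delta_x=1$ and $\delta_y=0$. So the visible non-resonant iterates are iterates of $x$ in two classes $\pm j$ mod $N_x$. By (\ref{3.1}) they all have degrees of the same parity. Thus $D_+D_-=0$, a contradiction. This proves Claim 2.

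\medskip
All degrees are now even. By (\ref{4.2}), $m_p=1$ for $p=4,6,8,\dots$, and $m_p=0$ otherwise. By (\ref{4.1}), the visible iterates with period in $S$ have distinct periods and one-dimensional $W$. Their degrees increase in steps of $2$ with the period.

Take a recurrence event well inside $S$. By (\ref{3.2}), the iterates $x^{k_x+j}$ have degree at least $d+4$, and the iterates $x^{k_x-j}$ have degree at most $d$. So the degree $d+2$ belongs to a central iterate.

Suppose that the degree $d$ belongs to some $x^{k_x-j}$. Then $x^j$ has degree $4$ and $h=2$, so $j\hm(x)=2$. By (E), $x$ is visible, and its degree lies between $4$ and $\hm(x)+2$. Hence $j=1$, which contradicts Theorem 3.3.

Therefore the degrees $d$ and $d+2$ both belong to central iterates. So there are exactly two prime closed characteristics $x$ and $y$, both are visible, and $k_xa_x\ne k_ya_y$. If $a_x/a_y$ were rational, a small $\epsilon$ would force $k_xa_x=k_ya_y$. So $a_x/a_y=\hm(x)/\hm(y)$ is irrational.

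The identity $M_+=1$ is a linear relation between $1/\hm(x)$ and $1/\hm(y)$ with positive rational coefficients. Hence both mean indices are irrational, and each orbit has an irrational angle.

List the visible iterates $z^j$, with $z\in\{x,y\}$ and $ja_z$ below a large bound, in increasing order of period. The iterates $z^{k_z+j}$ follow the event in this order, so the $z^j$ have degrees $4,6,\dots$. The iterates $z^{k_z-j}$ precede the event in the reverse order, so they have degrees $d-2,d-4,\dots$. Comparing with (\ref{3.2}) gives $h=1$ for each of them.

Thus for each $z\in\{x,y\}$, some iterate $F$ of the Poincar\'e map has eigenvalues $1,1,e^{\pm2\pi i\theta}$ with $\theta$ irrational, and $h=\nu_j=1$. By (E), its local Floer homology is one-dimensional, and it lies in even degree. By Proposition 3.1(c), its fixed point index is $1$. If $z$ were of finite type, Lemma 4.6 would give infinitely many prime closed characteristics. So neither $x$ nor $y$ is of finite type. This completes the proof of Theorem 1.2, and of Theorem 1.1. \hb

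\end{document}
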